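\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fz}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{\big|\!\big|\!\big|#1\big|\!\big|\!\big|}

\begin{document}

\title[Variational Calder\'on--Zygmund operators with two measures]{A $T1$ theorem for variational Calder\'on--Zygmund operators with two arbitrary measures}
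\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ and $w$ be locally finite measures on $\R^n$ satisfying the classical two weight $A_2$ condition, and let $T$ be a singular integral with a smooth kernel, not necessarily of convolution type. We prove that the $q$-variation ($q>2$), or the jump function, of the smooth truncations of $T$ is bounded from $L^2(\sigma)$ to $L^2(w)$ if and only if this operator and the linear adjoint of $T$ satisfy the testing conditions on indicators of cubes. No doubling, energy or maximal function hypothesis is made. This characterizes the two weight variational and jump inequalities for the Hilbert, Riesz and Beurling transforms, for measures without common point masses. The main step is a jump inequality for renormalized truncations which holds whenever $T$ itself is bounded.
\end{abstract}

\maketitle

\section{Introduction}

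Let $\sigma$ and $w$ be locally finite Borel measures on $\R^n$, let $d>0$, and fix an integer $N>\max(d,1)$. A smooth Calder\'on--Zygmund kernel of order $d$ is a function $K$, of class $C^N$ off the diagonal, with
\begin{equation}\label{kernel}
|\partial_x^\alpha\partial_y^{\alpha'}K(x,y)|\le |x-y|^{-d-|\alpha|-|\alpha'|},\qquad |\alpha|+|\alpha'|\le N.
\end{equation}
The classical setting is $d=n$, $\sigma=w=dx$. Fix a smooth nondecreasing function $\varphi$ equal to $0$ on $[0,1/2]$ and to $1$ on $[1,\infty)$. For $0<\eps\le\rho<\infty$ the truncated operator is
$$T_{\eps,\rho}f(x)=\int K(x,y)\Big[\varphi\Big(\frac{|x-y|}{\eps}\Big)-\varphi\Big(\frac{|x-y|}{\rho}\Big)\Big]f(y)\,d\sigma(y).$$
Its transpose $T^*_{\eps,\rho}$ integrates the same kernel against $g(x)\,dw(x)$. The $q$-variation of a family of numbers $z=(z_t)$ is
$$V_q(z)=\sup_{t_0<\dots<t_m}\Big(\sum_{i=1}^m|z_{t_i}-z_{t_{i-1}}|^q\Big)^{1/q}.$$
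It depends only on the increments of $z$, and we write $\cT f(x)$ for the family whose increments are $T_{\eps,\rho}f(x)$. Thus $V_\infty(\cT f)$ is the maximal singular integral.

Variational inequalities come from martingale theory and ergodic theory \cite{Lep,PX,Bou}. For convolution singular integrals they were obtained in \cite{CJRW1,CJRW2,JSW,MST}, and for odd kernels on uniformly rectifiable sets in \cite{MT}. The weighted estimates for general kernels in \cite{HLP,MTX,dZ} take the unweighted $L^2$ inequality as a hypothesis. Chen and Hong \cite{CH} verified this hypothesis for kernels which have integral zero, in each variable, over all annuli. They also conjectured that an $L^2$-bounded Calder\'on--Zygmund operator satisfies the variational inequality along any sequence of truncations which converges almost everywhere.

Convergence alone is not enough. Let $K(x,y)=|x-y|^{-n}\Psi'(\log|x-y|)$ with $\Psi(t)=\sin t/\log(e+t^2)$. The integrals of $K$ over annuli are multiples of increments of $\Psi$, so the operator is bounded on $L^2(dx)$ and its principal values exist almost everywhere. But if $f=1$ near $x$, the sharp truncations at the radii $e^{-\pi(j+1/2)}$ have infinite $q$-variation at $x$ for every $q<\infty$. What is needed is therefore a criterion, and the question behind \cite{CH} and the weighted papers above takes the following form.

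\smallskip
\noindent{\bf Problem.} For which $K$, $\sigma$ and $w$ is $\|V_q(\cT f)\|_{L^2(w)}\lesssim\|f\|_{L^2(\sigma)}$?
\smallskip

For the linear Hilbert transform the corresponding problem was solved by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU}, Lacey \cite{Lac} and Hyt\"onen \cite{Hyt}. The results we know of in higher dimensions involve energy conditions or restrictions on the measures; see \cite{LSSW} for a recent one. For maximal truncations, Lacey, Sawyer and Uriarte-Tuero \cite{LSU} gave a characterization in $L^p$, $1<p<\infty$, when $\sigma$ is doubling and, for general kernels, the maximal function satisfies both two weight inequalities. They test on all subsets of a cube and on the adjoints of all linearizations, and they ask whether this can be simplified. We know of no characterization in the literature for $q<\infty$, even for the Hilbert transform.

We solve the problem for smooth kernels under the $A_2$ condition, and we include the endpoint jump estimate. Let $N_\lambda(z)$ be the supremum of the $m$ for which there are $t_0<\dots<t_m$ with all $|z_{t_i}-z_{t_{i-1}}|>\lambda$. We measure jumps by the seminorm
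$$\cJ(z)=\sup_{t_0<\dots<t_m}\frac1{\sqrt m}\sum_{i=1}^m|z_{t_i}-z_{t_{i-1}}|.$$
By the usual greedy selection, at most $N_\lambda(z)$ increments of a chain $t_0<\dots<t_m$ exceed $2\lambda$. Hence
$$\sup_{\lambda>0}\lambda\sqrt{N_\lambda}\le\cJ\le4\sup_{\lambda>0}\lambda\sqrt{N_\lambda},\qquad V_q\lesssim\cJ\le V_2\quad(q>2).$$
An $L^2$ bound for $\cJ$ is thus a jump inequality with the supremum over $\lambda$ inside the norm. \emph{From now on $\cV$ denotes either $\cJ$ or $V_q$ with $2<q\le\infty$.}

Let $\cA,\fT,\fT^*,\fT_\cV$ be the best constants such that, for all cubes $Q$ and all $\eps\le\rho$,
\begin{align*}
\sigma(Q)w(Q)&\le\cA^2\ell(Q)^{2d}, &\int_Q|T_{\eps,\rho}1_Q|^2dw&\le\fT^2\sigma(Q),\\
\int_Q|T^*_{\eps,\rho}1_Q|^2d\sigma&\le(\fT^*)^2w(Q), &\int_Q\cV(\cT1_Q)^2dw&\le\fT_\cV^2\,\sigma(Q).
\end{align*}
Note that $\fT\le\fT_\cV$. Our main result is the following.

\begin{theorem}\label{main}
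Let $K$ satisfy \eqref{kernel}. For all locally finite measures $\sigma,w$ and all $f\in L^2(\sigma)$,
\begin{equation}\label{mainineq}
\|\cV(\cT f)\|_{L^2(w)}\lesssim(\cA+\fT_\cV+\fT^*)\|f\|_{L^2(\sigma)}.
\end{equation}
Conversely, the norm of $f\mapsto\cV(\cT f)$ is at least $\max(\fT_\cV,\fT^*)$. If $K$ is the vector Riesz kernel $(x-y)/|x-y|^{d+1}$ with $d\ge1$, or the Beurling kernel, and $\sigma,w$ have no common point masses, then this norm is comparable to $\cA+\fT_\cV+\fT^*$.
\end{theorem}

The dual condition involves only the linear operator. The case $\sigma=w$, $\sigma(B(x,r))\le r^d$, is a variational version of the non-homogeneous $T1$ theorem (cf.\ \cite{NTV1}).

Theorem \ref{main} comes from an estimate which needs no variational hypothesis at all. Fix a smooth function $\psi$, nonincreasing along rays, with $1_{[-4,4]^n}\le\psi\le1_{(-8,8)^n}$. For $\delta\le\eps\le\rho$ put
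$$M_\eps f(x)=\frac{\int\psi(\frac{x-y}\eps)f(y)\,d\sigma(y)}{\int\psi(\frac{x-y}\eps)\,d\sigma(y)},\qquad Z_\eps f=T_{\eps,\rho}f+M_\eps f\cdot T_{\delta,\eps}1,$$
where $0/0=0$. In $Z_\eps f(x)$ the part of $f$ near $x$ is replaced by an average of $f$, and not by zero.

\begin{theorem}\label{renorm}
Let $K$ satisfy \eqref{kernel}. Uniformly in $0<\delta<\rho<\infty$,
$$\|\cJ(Z_\eps f:\delta\le\eps\le\rho)\|_{L^2(w)}\lesssim(\cA+\fT+\fT^*)\|f\|_{L^2(\sigma)}.$$
\end{theorem}

So, under the $A_2$ condition, every smooth Calder\'on--Zygmund operator with uniformly bounded truncations satisfies the jump inequality, and all $q$-variational inequalities, once one explicit term is added. This may be viewed as a corrected form of the conjecture in \cite{CH}.

We also treat the sharp truncations $T^\flat_{\eps,\rho}f(x)=\int_{\eps<|x-y|\le\rho}K(x,y)f(y)\,d\sigma(y)$. The corresponding family and testing constants carry the superscript $\flat$.

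\begin{theorem}\label{sharp}
Let $K$ satisfy \eqref{kernel}.

{\rm(i)} Let $n=1$ and $\cA_1^2=\sup_I\sigma(I)\int(|I|+|x-x_I|)^{-2d}dw(x)$, where $x_I$ is the centre of the interval $I$. Then
$$\|\cV(\cT^\flat f)\|_{L^2(w)}\lesssim(\cA_1+\fT^\flat_\cV+\fT^{*\flat})\|f\|_{L^2(\sigma)}.$$
For the Hilbert transform and measures without common point masses, the best constant is comparable to $\cA_1+\fT^\flat_\cV+\fT^{*\flat}$.

{\rm(ii)} In any dimension the same inequality holds with $\cA$ in place of $\cA_1$, and with a constant depending also on $C_0,\theta>0$, provided that
\begin{equation}\label{annular}
\sigma\big(\{y:\big||x-y|-r\big|\le tr\}\big)\le C_0t^\theta\sigma(B(x,2r)),\qquad x\in\R^n,\ r>0,\ 0<t<1.
\end{equation}
\end{theorem}

Every doubling measure on $\R^n$ satisfies \eqref{annular}; see \cite{Buc}. We do not treat sharp truncations for arbitrary $\sigma$ when $n\ge2$, or exponents $p\ne2$. The proofs use $N>d$, so our theorems do not contain the result of \cite{CH} for kernels of Dini type.

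The linear two weight theory is not used in the proof. We split the operator into two triangular sums by a summation by parts as in \cite{BCR}, using random grids \cite{NTV1} in the form of \cite{GH}. The difficulty is to bound the variation of a triangular sum without an energy condition. For this we use polynomial projections in $L^2(w)$, which underlie the weighted Alpert wavelets of \cite{RSW}. The part orthogonal to polynomials of degree less than $N$ is controlled because the $A_2$ condition improves on non-doubling cubes, an observation used for positive operators in \cite{HLS}. We then restore the monomials one at a time. Each step is a weak type estimate, obtained by discarding half of a level set in the manner of the Nikishin--Maurey factorization \cite{Mau}, followed by a stopping time argument.

Section 2 contains three lemmas on variation, and Section 3 treats the triangular sums. Theorem \ref{renorm} is then split into two estimates, as in \cite{JSW,CH}. Changing $\rho$ does not affect the increments of $Z_\eps f$. So after enlarging $\rho$ and dilating we may take $\rho=1$, $\delta=2^{-\kappa-1}$ and $\eps\in\bigcup_{k=0}^\kappa\Gamma_k$, where $\Gamma_k=[2^{-k-1},2^{-k})$. Multiplying $w$ by a constant, we assume $\cA,\fT,\fT^*\le1$. We may take $K$ and $f$ real, and by Fatou's lemma $f$ bounded with compact support and $\|f\|_{L^2(\sigma)}=1$. In Section 4 we prove the dyadic jump estimate
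\begin{equation}\label{dyadic}
\|\cJ(Z_{2^{-k-1}}f:0\le k\le\kappa)\|_{L^2(w)}\lesssim1,
\end{equation}
and in Section 5 the short variational estimate
\begin{equation}\label{short}
\sum_{k=0}^\kappa\|V_1(Z_\eps f:\eps\in\Gamma_k)\|_{L^2(w)}^2\lesssim1.
\end{equation}
Together with \eqref{rules} below, these give Theorem \ref{renorm}. Theorems \ref{main} and \ref{sharp} are proved in Section 6.

\smallskip
\noindent{\bf Notation.} Implicit constants depend only on $n,d,N,q,\varphi,\psi$. Cubes are half-open with sides parallel to the axes, $\ell(Q)$ is the side length, $\lambda Q$ is the concentric dilate, and $Q^*=17Q$. The $j$th dyadic ancestor of $Q$ is $Q^{(j)}$. Inclusions need not be strict. An average over a null set is $0$.

\section{Three key lemmas}

Put $\|z\|_\cV=\sup_t|z_t|+\cV(z)$, and similarly for $V_1$ and $V_2$. These norms do not increase on passing to a subfamily and do not change when terms are repeated. If the index set is partitioned into intervals $G_m$, then
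\begin{equation}\label{rules}
\|zz'\|_\cV\le\|z\|_\cV\|z'\|_\cV,\qquad\|z\|_\cV^2\lesssim\sum_m\|z|_{G_m}\|_\cV^2 .
\end{equation}
The first inequality is the Leibniz rule, and it holds for $V_1$ as well. For the second, separate the increments inside each $G_m$ from those joining different intervals. At most two of the latter have an endpoint in a given $G_m$. Then use $\ell^2\subset\ell^q$, or Cauchy--Schwarz for $\cJ$. In particular $\|z\|_\cV\lesssim\|z\|_{\ell^2}$.

Let $\Sigma_0\subset\dots\subset\Sigma_\kappa$ be finite $\sigma$-algebras on a space with a finite measure $\mu$. For a real adapted sequence $X$ put
$$[X]^2=\int X_0^2+\sup\int\sum_i|X_{\tau_{i+1}}-X_{\tau_i}|^2,$$
the supremum being over stopping times $0=\tau_0\le\tau_1\le\dots\le\kappa$. For a martingale, $[X]=\|X_\kappa\|_2$, and the next lemma is an endpoint form of L\'epingle's inequality \cite{Lep,PX,Bou}. Its stopping times are variants of the usual ones (see \cite{ZK}). We need it for sequences which are not martingales.

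\begin{lemma}\label{lep}
We have $\int\|X\|_\cJ^2\lesssim[X]^2$. Moreover, there are functions $0=A_0\le\dots\le A_\kappa$, with $A_{k+1}$ measurable for $\Sigma_k$ and $\int A_\kappa\le[X]^2$, such that for all stopping times $\tau\le\tau'\le\kappa$,
\begin{equation}\label{control}
[X_{\cdot\wedge\tau'}-X_{\cdot\wedge\tau}]^2\le\int(A_{\tau'}-A_\tau).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_\kappa=0$ and, on each atom of $\Sigma_k$,
$$\Phi_k=\max_{k<\tau\le\kappa}\mathbb E\big(|X_\tau-X_k|^2+\Phi_\tau\,\big|\,\Sigma_k\big).$$
Then $\Phi$ is a supermartingale, and concatenating maximizers shows that $\int\Phi_0\le[X]^2$. Set $A_{k+1}-A_k=\Phi_k-\mathbb E(\Phi_{k+1}|\Sigma_k)$. Then $\int A_\kappa=\int\Phi_0$ and
\begin{equation}\label{cond}
\mathbb E(|X_{\tau'}-X_\tau|^2|\Sigma_\tau)\le\Phi_\tau-\mathbb E(\Phi_{\tau'}|\Sigma_\tau)=\mathbb E(A_{\tau'}-A_\tau|\Sigma_\tau).
\end{equation}
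Summing this along stopping times between $\tau$ and $\tau'$ gives \eqref{control}. Next, stop each time $|X_k|$ exceeds twice its value at the previous stop. Then $\max_k|X_k|$ is at most $2|X_0|$ or four times the last increment between stops. So $\|\max_k|X_k|\|_2\le4[X]$.

Fix $m\in\mathbb Z$. Let $\tau_0=0$ and let $\tau_{i+1}$ be the first $k>\tau_i$ with $|X_k-X_{\tau_i}|>2^m$ or $A_k-A_{\tau_i}>4^{m-1}$, or $\infty$ if there is none. Let $n_m$ count the finite $\tau_i$ with $i\ge1$. Let $\xi_i$ be the indicator of the event that $\tau_{i+1}<\infty$ and $A_{\tau_{i+1}}-A_{\tau_i}\le4^{m-1}$.

The last $k\le\tau_{i+1}\wedge\kappa$ with $A_k-A_{\tau_i}\le4^{m-1}$ is a stopping time, since $A$ is predictable. So \eqref{cond} and Chebyshev's inequality give $p_i:=\mathbb E(\xi_i|\Sigma_{\tau_i})\le\frac141_{\{\tau_i<\infty\}}$. The sum $Y_m=\sum_i(\xi_i-p_i)$ has orthogonal terms, whence $\int Y_m^2\le\int\sum_i\xi_i\le4^{-m}[X]^2$. Also
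$$n_m\le4^{1-m}A_\kappa+\sum_i\xi_i\le4^{1-m}A_\kappa+Y_m+\tfrac14(n_m+1).$$
Since $n_m$ is an integer, $4^mn_m\le8A_\kappa+2\cdot4^m|Y_m|$.

At most $n_m$ increments of any chain exceed $2^{m+1}$. Therefore, at each point and on any interval $G$ of times on which $X$ oscillates by at most $2^{l+2}$,
\begin{equation}\label{bdd}
\cJ(X|_G)^2\lesssim\sup_{m\le l}4^mn_m\le4^l+H_l(X),\qquad H_l(X):=8A_\kappa+4^{-l}\sum_{m\le l}16^mY_m^2 .
\end{equation}
Here $\int H_l(X)\lesssim[X]^2$.

Finally, let $\theta_l$ be the first time that $|X_k|>2^l$, and let $X^l=X_{\cdot\wedge\theta_{l+1}}-X_{\cdot\wedge\theta_l}$. By \eqref{control}, $\sum_l[X^l]^2\le[X]^2$. Apply \eqref{rules} to the intervals $[\theta_l,\theta_{l+1})$ and \eqref{bdd} to each $X^l$. This gives
$$\int\|X\|_\cJ^2\lesssim\sum_{l\in\mathbb Z}\Big(4^l\mu\{\max_k|X_k|>2^l\}+[X^l]^2\Big)\lesssim[X]^2.\qedhere$$
\end{proof}

Until the end of Section 3, $\cD$ is the finite tree of dyadic subcubes of a cube $Q_0$ of generations $0,\dots,\kappa$, and $k(Q)$ is the generation of $Q$. A \emph{symbol} is a real function $c$ on $\cD$. We put
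$$c^\sharp_Q=\|(c_L)_{L\supset Q}\|_\cJ,\qquad\cS_m(c)=\{\text{maximal cubes with }c_Q^\sharp>2^m\}.$$

\begin{lemma}\label{prod}
{\rm(a)} Let $z_t(x)$ be functions on $Q_0$, with $t$ ranging over consecutive intervals $G_0,\dots,G_\kappa$. For a symbol $c$ put $c_t(x)=c_Q$ when $x\in Q$ and $t\in G_{k(Q)}$. Then
$$\int_{Q_0}\|c_tz_t\|_\cV^2\,dw\lesssim\sum_{m\in\mathbb Z}4^m\sum_{S\in\cS_m(c)}\fz(S),\qquad\fz(S)=\int_S\big\|(z_t)_{t\in G_{k(S)}\cup\dots\cup G_\kappa}\big\|_\cV^2\,dw.$$

{\rm(b)} Let $\cS\subset\cD$, and let $\fz(S)\ge0$ be any numbers with $\sum_{S\in\cS,\,S\subset Q}\fz(S)\le\sigma(3Q)$ for all $Q\in\cD$. Then $\sum_{S\in\cS}\fz(S)\lesssim\sigma(\bigcup_{S\in\cS}S^*)$.
\end{lemma}

\begin{proof}
(a) For fixed $x$, split the index set into the intervals on which $2^m<c_Q^\sharp\le2^{m+1}$, and use both parts of \eqref{rules}. The product vanishes where $c^\sharp_Q=0$.

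(b) Let $U=\bigcup S^*$. Each $S$ lies in a maximal cube $Q\in\cD$ with $Q^*\subset U$. Suppose that two such cubes satisfy $3Q\cap3Q'\ne\emptyset$ and $\ell(Q')\le\ell(Q)/8$. Then the parent $L$ of $Q'$ has $L^*\subset Q^*$, contrary to maximality. So the triples of the maximal cubes have bounded overlap, and (b) follows.
\end{proof}

Given weights $\nu_I\ge0$ for $I\in\cD$, write $\nu[\cG]=\sum_{I\in\cG}\nu_I$ and $\nu(Q)=\sum_{I\subset Q}\nu_I$. We filter the measure space $(\cD,\nu)$ as follows: the atoms of $\Sigma_k$ are the sets $\{I:I\subset Q\}$ with $k(Q)=k$ and the singletons of earlier generations.

Orthogonal projections $(P_Q)_{Q\in\cD}$ on a real Hilbert space are \emph{nested} if their ranges increase with $Q$ and are orthogonal for disjoint cubes. Let $\Delta_Q=P_Q-\sum P_{Q'}$, the sum being over the children of $Q$ in $\cD$. The $\Delta_I$ are mutually orthogonal projections, and $P_Q=\sum_{I\subset Q}\Delta_I$. We set
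\begin{equation}\label{E}
\cE(c,v)=\sum_I(c_I^\sharp)^2\|\Delta_Iv\|^2\simeq\sum_m4^m\sum_{S\in\cS_m(c)}\|P_Sv\|^2 .
\end{equation}

List the monomials of degree less than $N$ as $e_0=1,e_1,\dots,e_{i_*}$ in order of nondecreasing degree, and let $W_i$ be the span of $e_0,\dots,e_i$. Let $E_Q^i$ be the orthogonal projection of $L^2(Q_0,w)$ onto $1_QW_i$, and let $P_Q^i=1_Q-E_Q^i$. For each $i$ the $P_Q^i$ are nested. For functions $h_Q$ defined on $Q$ put
$$\tn{h_Q}^2=\int_{Q_0}\|(h_Q(x))_{Q\ni x}\|_\cJ^2\,dw(x).$$
The next lemma is a L\'epingle inequality for polynomial projections with an arbitrary measure. The corresponding maximal inequality is a case of the matrix weighted Doob inequality \cite{CT,PPR}.

\begin{lemma}\label{poly}
For $0\le i\le i_*$, with $\cE$ formed from $(P^i_Q)$,
$$\tn{E^i_Qv}\lesssim\|v\|_{L^2(w)},\qquad\tn{c_QP_Q^iv}^2\lesssim\cE(c,v).$$
\end{lemma}

\begin{proof}
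For $i=0$ the first estimate is Lemma \ref{lep}. For any $i$, the first estimate implies the second. Indeed, on $Q\subset S$ we have $P^i_Qv=P^i_Sv-E^i_QP^i_Sv$, so Lemma \ref{prod}(a) applies with $\fz(S)\lesssim\|P^i_Sv\|^2$.

To pass from $i$ to $i+1$, let $e=e_{i+1}$, $\nu_I=\|\Delta_Ie\|^2$ and $h(I)=\langle v,\Delta_Ie\rangle/\nu_I$. Then
$$E_Q^{i+1}v=E_Q^iv+c_QP_Q^ie,\qquad c_Q=\frac{\langle v,P^i_Qe\rangle}{\|P^i_Qe\|^2}=\frac1{\nu(Q)}\sum_{I\subset Q}\nu_Ih(I).$$
Thus the $c_Q$ are values of the martingale generated by $h$ on $(\cD,\nu)$, and $\sum_I\nu_Ih(I)^2\le\|v\|^2$. By Lemma \ref{lep}, $\cE(c,e)=\sum_I\nu_I(c_I^\sharp)^2\lesssim\|v\|^2$. The two estimates for $i$ now give the first estimate for $i+1$.
\end{proof}

\section{A $T1$ type theorem for triangular sums}

In this section $\cA\le1$ and $s(Q)=\sigma(3Q)$. We use repeatedly that
\begin{equation}\label{basic}
s(Q)w(7Q)\lesssim\ell(Q)^{2d},\qquad\sum_{Q:\,Q^{(j)}=L}s(Q)\le3^ns(L).
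\end{equation}
We also use Vitali's selection in this form: every family in $\cD$ has a subfamily with disjoint triples such that each original cube $Q$ lies in $7L$ for a selected $L$ with $\ell(L)\ge\ell(Q)$.

For a symbol $\beta$ let $\dot\beta_Q=\beta_Q-\beta_{Q^{(1)}}$, with $\dot\beta_{Q_0}=\beta_{Q_0}$, and let $\cN\beta=\max_Q\beta_Q^\sharp1_{Q^*}$. A \emph{stopping family} is a set $\cF\subset\cD$ containing $Q_0$. The corona $\cC(F)$ consists of the cubes for which $F$ is the smallest member of $\cF$ containing them. Let $\beta^F$ be the symbol with increments $\dot\beta_L$ for $L\in\cC(F)\setminus\{F\}$ and with all other increments zero. Thus $\beta_Q^F=\beta_Q-\beta_F$ on $\cC(F)$. Define
$$[\beta]_\sigma^2=\sum_L\sigma(L^*)\dot\beta_L^2+\sup_\cF\sum_{F\in\cF}\|\cN\beta^F\|_{L^2(\sigma)}^2 .$$
For every stopping family,
\begin{equation}\label{super}
\|\cN\beta\|_{L^2(\sigma)}\lesssim[\beta]_\sigma,\qquad\sum_{F\in\cF}[\beta^F]_\sigma^2\le[\beta]_\sigma^2 .
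\end{equation}
The first inequality follows by taking $\cF=\{Q_0\}$. For the second, choose a stopping family $\cF_F$ for each $F$. The nonzero pieces of the $\beta^F$ are then distinct pieces of $\beta$ for the family $\cF\cup\bigcup_F(\cF_F\cap\cC(F))$.

Write $\|\phi\|_Q=\max_{|\alpha|\le N}\ell(Q)^{|\alpha|}\sup_Q|\partial^\alpha\phi|$. Fix functions $t_Q\in C^N(Q)$ with
$$\|t_Q\|_Q\lesssim\ell(Q)^{-d}s(Q).$$

\begin{theorem}\label{tri}
Suppose that $b_Q\in L^2(Q,w)$ satisfy $\|b_Q\|_{L^2(w)}^2\lesssim s(Q)$, and that $b_L=t_L+b_Q$ on each child $Q$ of $L$. Then for every symbol $\beta$,
$$\tn{\textstyle\sum_{L\supset Q}\dot\beta_LP_L^0b_L}\lesssim[\beta]_\sigma .$$
\end{theorem}

The induction needs a more flexible setting. A \emph{system of type $i$} consists of nested projections $P_Q$ on a real Hilbert space, linear maps $\Lambda_Q$ from $C^N(Q)$ to the range of $P_Q$ which vanish on $W_i$, and vectors $u_Q$ in the range of $P_Q$. We require
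\begin{gather}
P_Q\Lambda_L\phi=\Lambda_Q\phi,\qquad P_Qu_L=u_Q+\Lambda_Qt_L\qquad(Q\text{ a child of }L),\label{sys1}\\
\|\Lambda_Q\phi\|\le Cw(Q)^{1/2}\|\phi\|_Q,\qquad\|u_Q\|\le Cs(Q)^{1/2}.\label{sys2}
\end{gather}
In estimates for a system the constants may depend on $C$. We put $B\beta=\sum_L\dot\beta_Lu_L$.

\begin{lemma}\label{base}
For a system of type $i_*$ there are a stopping family $\mathcal R$ and vectors $v_R$, $R\in\mathcal R$, with the following property. Let $\hat Q$ be the smallest member of $\mathcal R$ containing $Q$, and let $\hat\beta_Q=\beta_{\hat Q}$. Then
\begin{gather}
P_Q\sum_{L\supset Q}\dot\beta_Lu_L=\hat\beta_QP_Qu_{Q_0}+\beta_Q^{\hat Q}P_Qv_{\hat Q}+y_Q,\label{dec}\\
\cE(\hat\beta,u_{Q_0})+\sum_{R\in\mathcal R}\cE(\beta^R,v_R)+\sum_Q\|y_Q\|^2\lesssim[\beta]_\sigma^2.\label{decb}
\end{gather}
\end{lemma}

\begin{proof}
Let $\eta=N-d>0$. Let $\mathcal R$ consist of the cubes $R$ with $s(R^{(j)})\le2^{j(N+d)}s(R)$ for all ancestors in $\cD$. Write $\hat Q=Q^{(j(Q))}$. Then $j(Q)$ is the first maximizer of $2^{-j(N+d)}s(Q^{(j)})$, so $s(Q)\le2^{-j(Q)(N+d)}s(\hat Q)$. By \eqref{basic} for $\hat Q$,
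\begin{equation}\label{gain}
w(Q)\|t_Q\|_Q^2\lesssim2^{-\eta j(Q)}s(Q).
\end{equation}
Subtracting a Taylor polynomial of degree $N-1$ in \eqref{sys2} gives
\begin{equation}\label{taylor}
\|\Lambda_Qt_L\|\lesssim2^{-kN}w(Q)^{1/2}\|t_L\|_L,\qquad L=Q^{(k)}.
\end{equation}

Put $z_Q=\sum_{L\subset Q,\ \hat L=\hat Q}\Lambda_Lt_L$ and $v_R=u_R-z_R$. Terms of $z_Q$ from one generation are orthogonal, so \eqref{gain} and \eqref{basic} give $\|z_Q\|^2\lesssim2^{-\eta j(Q)}s(Q)$. By \eqref{sys1},
\begin{equation}\label{vR}
P_Qv_{\hat Q}=u_Q-z_Q,\qquad\text{and hence}\quad\|P_Qv_{\hat Q}\|^2\lesssim s(Q).
\end{equation}
The left side of \eqref{dec} equals $\beta_Qu_Q+\sum_{L\supsetneq Q}\beta_L\Lambda_Qt_L$, while $P_Qu_{Q_0}=u_Q+\sum_{L\supsetneq Q}\Lambda_Qt_L$. So \eqref{dec} holds with
$$y_Q=(\beta_Q-\hat\beta_Q)z_Q+\sum_{Q\subsetneq L\subset\hat Q}(\beta_L-\hat\beta_L)\Lambda_Qt_L+\sum_{L\supsetneq\hat Q}(\beta_L-\beta_{\hat Q})\Lambda_Qt_L .$$

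By Cauchy--Schwarz, $2^{-\eta j(Q)}|\beta_Q-\hat\beta_Q|^2\lesssim\sum_{l\ge0}2^{-\eta l/2}\dot\beta_{Q^{(l)}}^2$. Thus \eqref{basic} gives
$$\sum_Q2^{-\eta j(Q)}s(Q)|\beta_Q-\hat\beta_Q|^2\lesssim[\beta]_\sigma^2 .$$
This bounds the square sum of the first term of $y_Q$. It also bounds that of the second, by \eqref{taylor}, \eqref{gain} and Minkowski's inequality in $k$. In the third term fix $j(Q)=j$ and $L=\hat Q^{(l)}$. For $R\in\mathcal R$ we have $w(R)\|t_{R^{(l)}}\|_{R^{(l)}}^2\lesssim s(R^{(l)})\le2^{l(N+d)}s(R)$. So the square sum is at most a constant times
$$2^{-2Nj}2^{-\eta l}\sum_{R\in\mathcal R}s(R)|\beta_{R^{(l)}}-\beta_R|^2\lesssim2^{-2Nj}2^{-\eta l}l^2[\beta]_\sigma^2.$$
The square roots are summable in $j$ and $l$. This proves the bound for $y_Q$.

Next let $R\in\mathcal R$, and let $Q\in\cD$ lie in $7R$ and have the same generation. Then $3Q^{(k)}\subset3R^{(k+2)}$, where a missing ancestor of $R$ is read as $Q_0$. By \eqref{taylor},
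$$\|P_Qu_{Q_0}\|\lesssim\sum_{k\ge0}2^{-kN}s(Q^{(k)})^{1/2}\lesssim s(R)^{1/2}.$$
The cubes of $\cS_m(\hat\beta)$ are disjoint and belong to $\mathcal R$, and $\hat\beta^\sharp\le\beta^\sharp$. Vitali's selection therefore gives
$$\sum_{S\in\cS_m(\hat\beta)}\|P_Su_{Q_0}\|^2\lesssim\sigma\{\cN\beta>2^m\}.$$
Hence $\cE(\hat\beta,u_{Q_0})\lesssim[\beta]_\sigma^2$ by \eqref{E} and \eqref{super}.

Finally, $\cS_m(\beta^R)\subset\cC(R)$. A cube containing a member of this family lies in $\cC(R)$ or contains $R$. By \eqref{vR}, Lemma \ref{prod}(b) applies to the numbers $\|P_Sv_R\|^2$. It gives $\cE(\beta^R,v_R)\lesssim\|\cN\beta^R\|_{L^2(\sigma)}^2$, and we sum over $R$.
\end{proof}

For a system of type $i<i_*$ write $e=e_{i+1}=x^\alpha$ and $p=|\alpha|\ge1$. Let $r_Q=\Lambda_Qe$, and let $\Pi_Q$ be the orthogonal projection onto $\R r_Q$. Define $\nu_I$, $\zeta_L$ and $c_Q$ by
\begin{equation}\label{defc}
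\nu_I=\|\Delta_Ir_I\|^2,\qquad\Pi_Lu_L=\zeta_Lr_L,\qquad c_Q=\sum_{L\supset Q}\dot\beta_L\zeta_L,
\end{equation}
with $\zeta_L=0$ if $r_L=0$. Let $x_Q$ be the centre of $Q$. Since $r_Q=\sum_{I\subset Q}\Delta_Ir_I$ and $e-(x-x_Q)^\alpha\in W_i$,
\begin{equation}\label{nu}
\nu(Q)=\|r_Q\|^2\lesssim\ell(Q)^{2p}w(Q),\qquad\sum_Q\nu(Q)\dot c_Q^2\lesssim\sum_Qs(Q)\dot\beta_Q^2\le[\beta]_\sigma^2.
\end{equation}

\begin{proposition}\label{ind}
Every system of type $i\in\{0,\dots,i_*\}$ satisfies $\|B\beta\|\lesssim[\beta]_\sigma$. If $i<i_*$, then also $\sum_I\nu_I(c_I^\sharp)^2\lesssim[\beta]_\sigma^2$.
\end{proposition}

\begin{proof}
For $i=i_*$ apply $\Delta_Q$ to \eqref{dec}. The left side becomes $\Delta_QB\beta$, and \eqref{decb} gives the result.

Now let $i<i_*$ and assume the result for all systems of type $i+1$. Since $P_Qr_L=r_Q$ for $Q\subset L$, the projections $P_Q'=P_Q-\Pi_Q$ are nested. Together with $P_Q'\Lambda_Q$ and $P_Q'u_Q$ they form a system of type $i+1$. Its operator $B'$ satisfies
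\begin{equation}\label{BB}
B\beta-B'\beta=\sum_L\dot\beta_L\zeta_Lr_L=\sum_Ic_I\Delta_Ir_I .
\end{equation}
So we have to estimate $c$ in $\ell^2(\nu)$. We disregard the points $I$ with $\nu_I=0$.

\smallskip
\emph{Step 1: a positive operator.} For $h\ge0$ let
$$\cK h(I)=\sum_{L\supset I}\ell(L)^{-d-p}\int_{3L}h\,d\sigma .$$
We claim that
\begin{equation}\label{weakK}
\lambda^2\nu[\cK h>\lambda]\lesssim\|h\|_{L^2(\sigma)}^2 .
\end{equation}
By Cauchy--Schwarz and \eqref{basic}, the term of $L$ is at most a constant times $\ell(L)^{-p}w(7L)^{-1/2}\|h\|_{L^2(3L,\sigma)}$. Since $\sum_m2^{m/2-mp}<\infty$, the inequality $\cK h(I)>\lambda$ forces some $L=I^{(m)}$ to satisfy
$$(2^{-m}\ell(L))^{2p}w(7L)\le C_12^{-m}\lambda^{-2}\int_{3L}h^2d\sigma$$
with a fixed constant $C_1$. Fix $m$ and apply Vitali's selection to these cubes $L$. Each of the corresponding $I$ lies in $7L$ for a selected $L$ and has $\ell(I)\le2^{-m}\ell(L)$. By \eqref{nu}, their total weight is $\lesssim2^{-m}\lambda^{-2}\|h\|^2$. Summing in $m$ proves \eqref{weakK}.

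It follows that every $\cG_0\subset\cD$ has a subset $\cG$ with
\begin{equation}\label{half}
\nu[\cG]\ge\tfrac12\nu[\cG_0],\qquad\sum_{I\in\cG}\nu_I\,\cK h(I)^2\lesssim\|h\|_{L^2(\sigma)}^2\quad\text{for all }h\ge0.
\end{equation}
Indeed, let $\phi=\cK^*1_{\cG_0}$. By \eqref{weakK} and duality, $\sum_{\cG_0}\nu_I\cK\phi(I)=\|\phi\|_{L^2(\sigma)}^2\le C_2\nu[\cG_0]$. Take $\cG=\{I\in\cG_0:\cK\phi(I)\le2C_2\}$. On $\cG$ we have $(\cK h)^2\le2C_2\,\cK(1_{\{\phi>0\}}h^2/\phi)$, and summation gives \eqref{half}.

\smallskip
\emph{Step 2: the weak type estimate.} We show that
\begin{equation}\label{weakc}
\lambda^2\nu[|c|>\lambda]\lesssim[\beta]_\sigma^2 .
\end{equation}
Choose $\cG$ as in \eqref{half} for $\cG_0=\{I:|c_I|>\lambda\}$. Let $\Delta_\cG=\sum_{I\in\cG}\Delta_I$ and $\partial_I\phi=\partial^\alpha\phi(x_I)/\alpha!$. The functional $\partial_I$ vanishes on $W_i$, and $\partial_Ie=1$. Define
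\begin{align*}
\Lambda_Q''\phi&=\Delta_\cG\Lambda_Q\phi-\sum_{I\in\cG,\ I\subset Q}(\partial_I\phi)\,\Delta_Ir_I,\\
u_Q''&=\Delta_\cG u_Q-\sum_{I\in\cG,\ I\subset Q}\Big(\sum_{I\subsetneq L\subset Q}\partial_It_L\Big)\Delta_Ir_I .
\end{align*}
With the original projections $P_Q$, these satisfy \eqref{sys1}, and $\Lambda''_Q$ vanishes on $W_{i+1}$. The first bound in \eqref{sys2} follows from \eqref{nu} and $|\partial_I\phi|\le\ell(Q)^{-p}\|\phi\|_Q$. The second follows from \eqref{half}, because the inner sum in $u_Q''$ is $O(\cK1_{3Q}(I))$.

We have thus obtained a system of type $i+1$ whose constant is independent of $\cG$. By \eqref{BB}, its operator $B''$ satisfies, for $I\in\cG$,
$$\Delta_I(B''\beta-B'\beta)=(c_I-\tilde c_I)\Delta_Ir_I,\qquad\tilde c_I=\sum_{L\supsetneq I}\beta_L\partial_It_L.$$
The induction hypothesis gives $\sum_{I\in\cG}\nu_I|c_I-\tilde c_I|^2\lesssim[\beta]_\sigma^2$. Also $|\tilde c_I|\lesssim\cK(\cN\beta)(I)$. At each point of $\cG$, one of $|c_I-\tilde c_I|$ and $|\tilde c_I|$ exceeds $\lambda/2$. So \eqref{weakK} and \eqref{super} give $\lambda^2\nu[\cG]\lesssim[\beta]_\sigma^2$, and \eqref{weakc} follows.

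\smallskip
\emph{Step 3: the strong type estimate.} For a stopping family, let $c(F)$ be the symbol obtained from $\beta^F$ by \eqref{defc}. Construct $\cF$ starting from $Q_0$, by taking as successors of $F$ the maximal $S\subsetneq F$ with $|c_S|>4|c_F|$. Then
$$\sum_I\nu_Ic_I^2\le16\sum_{S\in\cF}\nu(S)c_S^2.$$
The cubes $S$ with $|c_S|\le2|\dot c_S|$, which include $Q_0$, contribute $O([\beta]_\sigma^2)$ by \eqref{nu}. Any other successor $S$ of $F$ satisfies
$$4|c_F|<|c_S|<2|c_{S^{(1)}}|\le8|c_F|.$$
Hence $|c(F)_I|=|c_{S^{(1)}}-c_F|>|c_F|>0$ for all $I\subset S$. By \eqref{weakc} for $\beta^F$ with $\lambda=|c_F|$, these successors contribute $O([\beta^F]_\sigma^2)$. Now \eqref{super} gives
\begin{equation}\label{strongc}
\sum_I\nu_Ic_I^2\lesssim[\beta]_\sigma^2,
\end{equation}
and \eqref{BB} gives the bound for $B$.

\smallskip
\emph{Step 4: the variation of $c$.} Let $X_k(I)=c_Q$, where $Q$ is the ancestor of $I$ of generation $\min(k,k(I))$. This sequence is adapted on $(\cD,\nu)$, and $\|X(I)\|_\cJ=c_I^\sharp$. Given stopping times $0=\tau_0\le\tau_1\le\cdots$, let $\cF$ consist of the cubes $F$ such that some $\tau_j$ equals $k(F)$ on $\{I:I\subset F\}$. A nonzero increment $X_{\tau_{j+1}}(I)-X_{\tau_j}(I)$ starts at some $F\in\cF$. It equals $c(F)_I$, plus $\dot c_S$ if $I$ lies in a successor $S$ of $F$. Thus
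$$\sum_j|X_{\tau_{j+1}}(I)-X_{\tau_j}(I)|^2\le2\sum_{F\in\cF}c(F)_I^2+2\sum_{S\supset I}\dot c_S^2 .$$
By \eqref{strongc} for each $\beta^F$, together with \eqref{super} and \eqref{nu}, we get $[X]\lesssim[\beta]_\sigma$. Lemma \ref{lep} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tri}]
For each $i$, the projections $P_Q^i$, the maps $\phi\mapsto P_Q^i\phi$ and the vectors $P_Q^ib_Q$ form a system of type $i$. For it $\Pi_Q=P_Q^i-P_Q^{i+1}$. Write $P^0_L=P_L^{i_*}+\sum_{i<i_*}(P_L^i-P_L^{i+1})$, and note that $E_Q^iP_L^i=0$ unless $L\supsetneq Q$.

For $i<i_*$ we have, on $Q$,
$$\sum_{L\supset Q}\dot\beta_L(P_L^i-P_L^{i+1})b_L=E_Q^i\Big(\sum_L\dot\beta_L\zeta_Lr_L\Big)+c_QP_Q^ie_{i+1}.$$
Both terms are controlled by Lemma \ref{poly} and Proposition \ref{ind}, in view of \eqref{BB}. For $i=i_*$ we have, on $Q$,
$$\sum_{L\supset Q}\dot\beta_Lu_L=E_Q^{i_*}B\beta+P_Q^{i_*}\sum_{L\supset Q}\dot\beta_Lu_L .$$
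The first term is treated in the same way. For the second use \eqref{dec}. The cubes $Q\ni x$ with $\hat Q=R$ form an interval of generations. So by \eqref{rules} and Lemma \ref{poly}, the square of its norm is bounded by a constant times the left side of \eqref{decb}.
\end{proof}

\section{Proof of Theorem \ref{renorm}---The dyadic jump estimate \eqref{dyadic}}

\subsection{Linearization and averages}
A \emph{test sequence} for a measure $\mu$ is a sequence $h_0,\dots,h_\kappa$ of real measurable functions of the following form. For each $x$ there are integers $-1\le k_0<\dots<k_m\le\kappa$ such that $k\mapsto h_k(x)$ is constant on each $(k_{i-1},k_i]$, vanishes elsewhere, and is bounded by $H(x)/\sqrt m$. Here $H$ is bounded with compact support, and $\|H\|_{L^2(\mu)}\le1$. For any numbers $z_{-1},\dots,z_\kappa$,
\begin{equation}\label{test}
\Big|\sum_k(z_k-z_{k-1})h_k(x)\Big|\le H(x)\cJ(z),\qquad\|(h_k(x))_k\|_{V_2}\lesssim H(x).
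\end{equation}
Conversely, if the $z_k$ are bounded real functions with compact support, then $\|\cJ(z)\|_{L^2(\mu)}=\sum_k\int(z_k-z_{k-1})h_k\,d\mu$ for some test sequence. The constant sequence $h_k=f$ is a test sequence for $\sigma$.

Translate the standard dyadic grid by $\omega$, uniformly distributed in $[0,32)^n$. For $k\ge-5$ let $\cD_k$ consist of its cubes of side $2^{-k}$. Let $E_k$ be the conditional expectation on $\cD_k$ with respect to $\mu$, and let $D_k=E_k-E_{k-1}$. Let $(\phi_Q)_{Q\in\cD_k}$ be a smooth partition of unity with $0\le\phi_Q\le1_{2Q}$ and $|\nabla\phi_Q|\lesssim2^k$. For a test sequence and $Q\in\cD_k$, $0\le k\le\kappa$, put
$$\beta_Q=\frac1{\mu(Q^*)}\int_{Q^*}h_k\,d\mu,\qquad\tilde h_k=\sum_{Q\in\cD_k}\beta_Q\phi_Q,\qquad\tilde h_{-1}=0.$$
Then $\beta$ is a symbol on the tree below each $Q_0\in\cD_0$, and it vanishes on all but finitely many trees. We now let $[\beta]_\mu^2$ denote the sum over these trees of the quantity defined in Section 3, with $\mu$ in place of $\sigma$. Write $|\phi|_Q=\sup_Q|\phi|+\ell(Q)\sup_Q|\nabla\phi|$.

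\begin{lemma}\label{avg}
There are numbers $a_Q\ge0$ with $\mathbb E_\omega\sum_Qa_Q^2\lesssim1$ and $[\beta]_\mu^2\lesssim1+\sum_Qa_Q^2$, such that for $Q\in\cD_k$, $0\le k\le\kappa$,
\begin{gather}
\|E_kh_k-\beta_Q\|_{L^2(Q^*,\mu)}+\sup_{m\ge1}m^{-1}\|D_{k+m}h_k\|_{L^2(Q^*,\mu)}\lesssim a_Q,\label{a0}\\
\Big|\int_{Q'}\phi\,(h_k-\beta_Q)\,d\mu\Big|\lesssim a_Q\Big(\int_{Q'}|\phi|\,d\mu\Big)^{1/2}\quad\text{if }Q'\in\cD_k,\ Q'\subset Q^*,\ |\phi|_{Q'}\le1,\label{a1}\\
\mu(3Q)^{1/2}\big(|\dot\beta_Q|+|\tilde h_k-\beta_Q|_{3Q}+|\tilde h_{k-1}-\beta_Q|_{3Q}\big)\lesssim a_Q.\label{a2}
\end{gather}
\end{lemma}

\begin{proof}
Put $X_k=E_kh_k$. We first show that, for every $\omega$,
\begin{equation}\label{dual}
\sum_k\|D_{k+m}h_k\|_2^2\lesssim1\quad(m\ge-4),\qquad[X]\lesssim1.
\end{equation}
The first sum equals $\int\sum_kh_kD_{k+m}h_k\,d\mu$. The functions $D_{k+m}h_k$ are martingale differences, so \eqref{test} and Lemma \ref{lep} bound this sum by a constant times its square root. For stopping times $\tau_i$ write
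$$X_{\tau_{i+1}}-X_{\tau_i}=E_{\tau_{i+1}}(h_{\tau_{i+1}}-h_{\tau_i})+v_i,\qquad v_i=(E_{\tau_{i+1}}-E_{\tau_i})h_{\tau_i}.$$
The first terms are square summable by the $V_2$ bound in \eqref{test}. Also $\sum_i\|v_i\|_2^2=\int\sum_kh_k\sum_{i:\tau_i=k}v_i\,d\mu$. At each point, the sums $\sum_{i:\tau_i\le k}v_i$ form a subsequence, with repetitions, of the martingale $\sum_{i<j}v_i$. So the same argument gives $\sum_i\|v_i\|_2^2\lesssim1$. This proves \eqref{dual}.

Define first
$$a_Q^2=\int_{Q^*}|X_k-\beta_Q|^2d\mu+\sum_{m\ge1}m^{-2}\int_{Q^*}|D_{k+m}h_k|^2d\mu.$$
The second terms have bounded sum by \eqref{dual}. The first term depends only on $Q$ and the partition $\cD_k$. Given this partition, the event $Q^*\subset Q^{(5)}$ has probability $2^{-n}$. On that event the first term is at most $\int_{Q^*}|(E_k-E_{k-5})h_k|^2d\mu$, since $\beta_Q$ is the mean of $X_k$ over $Q^*$. Hence \eqref{dual} gives $\mathbb E_\omega\sum a_Q^2\lesssim1$.

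Estimate \eqref{a0} is immediate. For \eqref{a1}, expand $h_k-\beta_Q=X_k-\beta_Q+\sum_{m\ge1}D_{k+m}h_k$. In the $m$th term replace $\phi$ by $\phi-E_{k+m-1}\phi$, and use
$$\int_{Q'}|\phi-E_{k+m-1}\phi|^2d\mu\lesssim2^{-m}\int_{Q'}|\phi|\,d\mu .$$

If $Q'\in\cD_k$ and $Q'\subset5Q$, then $3Q\subset(Q')^*$, so $\mu(3Q)^{1/2}|\beta_Q-\beta_{Q'}|\le a_Q+a_{Q'}$. Similarly,
$$\mu(Q^*)^{1/2}|\dot\beta_Q|\le a_Q+a_{Q^{(1)}}+\|X_k-X_{k-1}\|_{L^2(Q^*,\mu)},$$
with $X_{-1}=0$ and $a_{Q^{(1)}}=0$ if $k=0$. So the left sides of \eqref{a2}, and the numbers $\mu(Q^*)^{1/2}\dot\beta_Q$, have square sum $\lesssim1+\sum a_Q^2$. We add the left side of \eqref{a2} to $a_Q$.

It remains to estimate $\sum_F\|\cN\beta^F\|_2^2$ for given stopping families. For $k\ge k(F)$ let $U_k^F$ be the union of the $Q^*$ with $Q\in\cC(F)\cap\cD_k$. These sets decrease with $k$ and are unions of cubes of $\cD_k$. Let $\tau_F(y)$ be the first $k\ge k(F)$ with $y\notin U_k^F$, or $\kappa$ if there is none. Comparing $\beta_L$ with $X_{k(L)}$ on $L^*$, we obtain
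$$(\cN\beta^F)^2\lesssim\|X_{\cdot\wedge\tau_F}-X_{\cdot\wedge k(F)}\|_\cJ^2+\sum_{L\in\cC(F)}1_{L^*}|X_{k(L)}-\beta_L|^2 .$$
The last terms contribute at most $\sum a_L^2$. By Lemma \ref{lep} and \eqref{control}, the integral of the first term is $\lesssim\sum_{k(F)\le k<\kappa}\int_{U_k^F}(A_{k+1}-A_k)\,d\mu$. For each $k$, a point lies in at most $17^n$ of the sets $U_k^F$. So the sum over $F$ is $\lesssim[X]^2\lesssim1$.
\end{proof}

\subsection{Reduction to two triangular sums}
Let $z_k=Z_{2^{-k-1}}f$ for $0\le k\le\kappa$, and let $z_{-1}=0$. Choose a test sequence $(g_k)$ for $w$ with
$$\|\cJ(z)\|_{L^2(w)}=\sum_k\langle z_k-z_{k-1},g_k\rangle_w .$$
No grid has been used so far. Apply Lemma \ref{avg} to $(f,\sigma)$, obtaining $\beta,\tilde f_k,a_Q$, and to $((g_k),w)$, obtaining $\gamma,\tilde g_k,a_Q'$. Fix $\omega$ so that $\sum a_Q^2+\sum(a'_Q)^2\lesssim1$. Then $[\beta]_\sigma+[\gamma]_w\lesssim1$. Write
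$$T_k=T_{2^{-k-1},2^{-k}},\qquad T^k=T_{\delta,2^{-k}},\qquad b_k=T^k1,\qquad b_k^*=(T^k)^*1,$$
so that $T_k=T^k-T^{k+1}$ and $T^{\kappa+1}=0$. Put $\beta_k=\sum_{Q\in\cD_k}\beta_Q1_Q$ and $\beta_{-1}=0$, and define $\gamma_k$ likewise. The sign $\equiv$ will mean equality up to $O(1)$.

On a cube $Q\in\cD_k$, the functions $T_k\phi$ and $T^k\phi$ depend only on $\phi|_{3Q}$. Testing on $3Q$ gives $\|b_j\|_{L^2(Q,w)}\le s(Q)^{1/2}$ for $j\ge k$. More generally,
\begin{equation}\label{comm}
\|T^k\phi\|_{L^2(Q,w)}\lesssim|\phi|_{3Q}\,s(Q)^{1/2}.
\end{equation}
Indeed, on $Q$ we have
$$|T^k\phi-\phi b_k|\lesssim|\phi|_{3Q}\sum_{j\ge k}2^{k-j}\sum_{I\in\cD_j,\,I\subset Q}\ell(I)^{-d}s(I)1_I,$$
and each inner sum has norm $\lesssim s(Q)^{1/2}$ by \eqref{basic}. The same estimates hold for the transposes, with $\sigma$ and $w$ interchanged.

Let $x\in Q\in\cD_k$ and $\eps\in\Gamma_k$. Then $1_{3Q}\le\psi((x-\cdot)/\eps)\le1_{Q^*}$, so \eqref{a1} gives
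\begin{equation}\label{Mbeta}
s(Q)^{1/2}|M_\eps f(x)-\beta_Q|\lesssim a_Q .
\end{equation}
Thus $z_k$ differs from $\sum_{j\le k}T_jf+\beta_kb_{k+1}$ by a sequence of norm $O(1)$ in $L^2(w;\ell^2)$. By \eqref{test},
\begin{equation}\label{start}
\|\cJ(z)\|_{L^2(w)}\equiv\sum_k\langle T_kf,g_k\rangle_w+\sum_k\langle\beta_kb_{k+1}-\beta_{k-1}b_k,g_k\rangle_w .
\end{equation}
Split the first sum as
$$\sum_k\langle T_kf,g_k-\tilde g_k\rangle_w+\sum_k\langle f-\tilde f_k,T_k^*\tilde g_k\rangle_\sigma+\sum_k\langle T_k\tilde f_k,\tilde g_k\rangle_w=:I_1+I_2+I_3 .$$

For $I_1$, apply \eqref{a1} to the kernel of $T_k$ and to its gradient in $x$. This gives $|T_k(f-\beta_Q)|_Q\lesssim\ell(Q)^{-d}s(Q)^{1/2}a_Q$. By \eqref{a1} and \eqref{a2},
$$\Big|\int_Q\phi\,(g_k-\tilde g_k)\,dw\Big|\lesssim|\phi|_Q\,w(Q)^{1/2}a_Q'.$$
By \eqref{basic}, replacing $T_kf$ by $\beta_QT_k1$ on $Q$ therefore costs $O(a_Qa_Q')$. The term $I_2$ is treated in the same way, since \eqref{a2} gives $|T_k^*(\tilde g_k-\gamma_Q)|_Q\lesssim\ell(Q)^{-d}w(3Q)^{1/2}a_Q'$. Hence
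$$I_1\equiv\sum_k\langle\beta_k(b_k-b_{k+1}),g_k-\tilde g_k\rangle_w,\qquad I_2\equiv\sum_k\langle f-\tilde f_k,\gamma_k(b_k^*-b_{k+1}^*)\rangle_\sigma .$$

For $I_3$, summation by parts followed by \eqref{comm} and \eqref{a2} gives
\begin{align*}
I_3&=\sum_k\langle T^k\tilde f_k,\tilde g_k-\tilde g_{k-1}\rangle_w+\sum_k\langle\tilde f_k-\tilde f_{k-1},(T^k)^*\tilde g_{k-1}\rangle_\sigma\\
&\equiv\sum_k\langle\beta_{k-1}b_k,\tilde g_k-\tilde g_{k-1}\rangle_w+\sum_k\langle\tilde f_k-\tilde f_{k-1},\gamma_{k-1}b_k^*\rangle_\sigma .
\end{align*}
Again the error on each cube is $O(a_Qa_Q')$.

Insert these expressions into \eqref{start}. Since $\beta_{-1}=\gamma_{-1}=0$ and $b_{\kappa+1}=b^*_{\kappa+1}=0$, the sums telescope to
$$\|\cJ(z)\|_{L^2(w)}\equiv\sum_k\langle(\beta_k-\beta_{k-1})b_k,g_k-\tilde g_k\rangle_w+\sum_k\langle f-\tilde f_k,(\gamma_k-\gamma_{k-1})b_k^*\rangle_\sigma .$$

On $Q\in\cD_k$ we have $\|\dot\beta_Qb_k\|_{L^2(Q,w)}\lesssim a_Q$ and $\|\tilde g_k-E_Q^0g_k\|_{L^2(Q,w)}\lesssim a_Q'$. So the first sum equals
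$$\sum_k\Big\langle\sum_{Q\in\cD_k}\dot\beta_QP_Q^0b_k,\ g_k\Big\rangle_w+O(1).$$
By \eqref{kernel}, Theorem \ref{tri} applies on each tree with $t_Q=T_k1|_Q$ and $b_Q=b_k1_Q$. Together with \eqref{test}, it shows that this expression is $O([\beta]_\sigma+1)=O(1)$. The second sum is $O([\gamma]_w+1)=O(1)$ by the same argument for the transposed kernel, with $\sigma$ and $w$ interchanged. This proves \eqref{dyadic}.\qed

\section{Proof of Theorem \ref{renorm}---The short variational estimate \eqref{short}}

Keep the grid and the numbers $\beta_Q,a_Q$. Let $x\in Q\in\cD_k$ and $\ell=\ell(Q)$. All variations in this section are taken over $\eps\in\Gamma_k$. We may assume $s(Q)>0$, since otherwise $Z_\eps f(x)$ is constant on $\Gamma_k$ and $T_{\delta,\eps}1(x)=0$. Up to a term independent of $\eps$,
$$Z_\eps f=-T_{\ell/2,\eps}(f-\beta_Q)+(M_\eps f-\beta_Q)T_{\delta,\eps}1 .$$
Apply \eqref{a1} to the $\eps$-derivative of the kernel. The first term then has $1$-variation $\lesssim\ell^{-d}s(Q)^{1/2}a_Q$, and by \eqref{basic} this is $O(a_Q)$ in $L^2(Q,w)$.

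For the second term let $\psi_\eps=\psi((x-\cdot)/\eps)$ and $G(\eps)=\int\psi_\eps\,d\sigma\ge s(Q)$. We have $\partial_\eps\psi_\eps\ge0$. Applying \eqref{a1} to $\psi_\eps$ and to $\ell\,\partial_\eps\psi_\eps$ gives
$$|\partial_\eps M_\eps f(x)|\lesssim a_Q\Big(\frac{(G'/\ell)^{1/2}}{G}+\frac{G'}{G^{3/2}}\Big)\lesssim a_Q\Big(\frac1{\ell\,G^{1/2}}+\frac{G'}{G^{3/2}}\Big).$$
Integrating and using \eqref{Mbeta}, we get $\|M_\eps f(x)-\beta_Q\|_{V_1}\lesssim a_Qs(Q)^{-1/2}$. On the other hand, $\|T_{\delta,\eps}1\|_{V_1}\lesssim|b_k|+\ell^{-d}s(Q)$, which is $O(s(Q)^{1/2})$ in $L^2(Q,w)$. Hence
\begin{equation}\label{shortM}
\int_Q\|(M_\eps f-\beta_Q)T_{\delta,\eps}1\|_{V_1}^2\,dw\lesssim a_Q^2 .
\end{equation}
Summing over $Q$ proves \eqref{short}, and with it Theorem \ref{renorm}.\qed

\section{Proof of Theorems \ref{main} and \ref{sharp}}

We keep the reductions of Section 1 and the grid of Section 4, and we normalize the constants on the right side of the inequality to be proved so that they are at most $1$. By monotone convergence it suffices to consider $\delta\le\eps<1$. Put $\beta_\eps=\beta_k$ for $\eps\in\Gamma_k$.

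We first record a consequence of Lemma \ref{prod}. Suppose that a family $z_\eps$ satisfies $\int_Q\|(z_\eps)_{\delta\le\eps<\ell(Q)}\|_\cV^2\,dw\lesssim s(Q)$ for all cubes $Q$ of our trees. These integrals are superadditive in $Q$, so the two parts of the lemma give
\begin{equation}\label{emb}
\int\|\beta_\eps z_\eps\|_\cV^2\,dw\lesssim\sum_{Q_0\in\cD_0}\sum_m4^m\sigma\{\cN\beta>2^m\}\lesssim[\beta]_\sigma^2\lesssim1,
\end{equation}
where $\cN\beta$ is formed on the tree below $Q_0$.

\subsection{Proof of Theorem \ref{main}}
We have
$$T_{\eps,1}f=Z_\eps f-(M_\eps f-\beta_\eps)T_{\delta,\eps}1-\beta_\eps T_{\delta,\eps}1 .$$
The first term is controlled by Theorem \ref{renorm}, and the second by \eqref{shortM} and \eqref{rules}. For the third use \eqref{emb} with $z_\eps=T_{\delta,\eps}1$. Its hypothesis is the variational testing condition on $3Q$, since $z_\delta=0$ and $z_\eps=T_{\delta,\eps}1_{3Q}$ on $Q$. This proves \eqref{mainineq}.

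Conversely, let $\mathfrak N$ be the norm of $f\mapsto\cV(\cT f)$. Clearly $\fT_\cV\le\mathfrak N$. Each $T_{\eps,\rho}$ has norm at most $\mathfrak N$, so $\fT^*\le\mathfrak N$.

For the Riesz kernel, multiply the truncated kernel by $x-y=(x-x_Q)-(y-x_Q)$ and integrate over $Q\times Q$. The result is $O(\mathfrak N\ell(Q)\sigma(Q)^{1/2}w(Q)^{1/2})$. On the other hand,
$$(x-y)\cdot K(x,y)=|x-y|^{1-d}\gtrsim\ell(Q)^{1-d},$$
and the diagonal is null for $w\times\sigma$. Letting $\eps\to0$ and $\rho\to\infty$ gives $\cA\lesssim\mathfrak N$. For the Beurling kernel $(x-y)^{-2}$ on $\mathbb C$, multiply by $(x-y)^2$ instead.\qed

\subsection{Proof of Theorem \ref{sharp}}
We have $T_{\eps,\rho}=\int\varphi'(t)T^\flat_{t\eps,t\rho}\,dt$. So $\fT_\cV\le\fT_\cV^\flat$ and $\fT^*\le\fT^{*\flat}$, and Theorem \ref{main} applies; note that $\cA\lesssim\cA_1$. Moreover,
$$T^\flat_{\eps,\rho}=T_{\eps,\rho}-U_\eps+U_\rho,\qquad U_\eps=\int_{1/2}^1\varphi'(t)T^\flat_{t\eps,\eps}\,dt .$$
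The family $U_\eps1$ satisfies the hypothesis of \eqref{emb}. Indeed, its increments are controlled by the two variational testing conditions, and $|U_{\ell(Q)}1|\lesssim\ell(Q)^{-d}s(Q)$ on $Q$. It remains to estimate $U_\eps(f-\beta_Q)(x)$ for $x\in Q\in\cD_k$ and $\eps\in\Gamma_k$. By \eqref{rules}, it suffices to prove
\begin{equation}\label{theta}
\sum_Q\int_Q\Theta_Q^2\,dw\lesssim1,\qquad\Theta_Q=V_2\big(T^\flat_{r,\ell(Q)}(f-\beta_Q):\ell(Q)/4\le r\le\ell(Q)\big).
\end{equation}

\emph{Case {\rm(ii)}.} This is the usual boundary argument, as in \cite[Section 5]{CH}. Write $f-\beta_Q=\sum_{m\ge0}f_m$, where $f_0=E_kf-\beta_Q$ and $f_m=D_{k+m}f$ for $m\ge1$. Let $G$ be an annulus centred at $x$ with radii in $[\ell(Q)/4,\ell(Q)]$. On cubes of $\cD_{k+m-1}$ contained in $G$, the cancellation of $f_m$ gains a factor $2^{-m}$. The rest of $G$ has measure $\lesssim2^{-m\theta}\sigma(Q^*)$ by \eqref{annular}. Thus, for all $m\ge0$,
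$$\Big|\int_GK(x,y)f_m(y)\,d\sigma(y)\Big|\lesssim(2^{-m}+2^{-m\theta/2})\ell(Q)^{-d}\sigma(Q^*)^{1/2}\|f_m\|_{L^2(G,\sigma)} .$$
Sum the squares over disjoint annuli, and then sum in $m$ using \eqref{a0}. This gives $\Theta_Q\lesssim\ell(Q)^{-d}\sigma(Q^*)^{1/2}a_Q$, and \eqref{theta} follows from $\cA\le1$.

\emph{Case {\rm(i)}.} Let $\chi$ be a nondecreasing map from an interval to $\R$ which carries Lebesgue measure to $\sigma$. Let $h=f\circ\chi$, extended by zero, and let $I_Q=\chi^{-1}(Q^*)$. Then $|I_Q|=\sigma(Q^*)$, and $\beta_Q$ is the mean of $h$ over $I_Q$. For an interval $I$ with mean $h_I$, set
$$\Omega(I)^2=\sup\sum_i\Big|\int_{I_i}(h-h_I)\Big|^2,$$
the supremum being over disjoint subintervals $I_i\subset I$. Integrating by parts on each side of $x$ shows that $\Theta_Q\lesssim\ell(Q)^{-d}\Omega(I_Q)$ on $Q$. Also $\Omega(I)\le2\Omega(I')$ when $I\subset I'$.

Discard the cubes with $\sigma(Q^*)=0$. By the one-third trick, assign to each remaining $Q$ an interval $I\supset I_Q$ from one of three fixed dyadic grids, with $|I|\le8|I_Q|$. On such an $I$ write $h-h_I=\sum_{m\ge0}h_m$, where the martingale difference $h_m$ has mean zero on the dyadic intervals of length $2^{-m}|I|$. Then $|\int_{I_i}h_m|^2\lesssim2^{-m}|I|\int_{I_i}h_m^2$. Therefore
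$$\frac{\Omega(I)^2}{|I|}\lesssim\sum_m2^{-m/2}\int_Ih_m^2,\qquad\text{and hence}\qquad\sum_I\frac{\Omega(I)^2}{|I|}\lesssim\|h\|_2^2=1.$$

So \eqref{theta} follows once we show that, for each $I$, the sum of $\sigma(Q^*)w(Q)\ell(Q)^{-2d}$ over the cubes assigned to $I$ is bounded. Each such $I_Q$ contains one of $17$ equally spaced points of $\overline I$. The cubes thus fall into boundedly many classes, in each of which the $Q^*$ have a common point. Let $Q_1$ be a smallest cube of a class. Every $Q$ in the class has $\sigma(Q^*)\le8\sigma(Q_1^*)$, and $\ell(Q)\gtrsim\ell(Q_1^*)+|x-x_{Q_1}|$ for $x\in Q$. The sum over the class is therefore at most a constant times
$$\sigma(Q_1^*)\int\frac{dw(x)}{(\ell(Q_1^*)+|x-x_{Q_1}|)^{2d}}\le\cA_1^2\le1 .$$
This proves the inequality in (i).

Finally, consider the Hilbert transform, and let $\mathfrak N$ be the norm of $f\mapsto\cV(\cT^\flat f)$. As in the proof of Theorem \ref{main}, $\cA+\fT^\flat_\cV+\fT^{*\flat}\lesssim\mathfrak N$. For $x\notin3I$ we have $\cV(\cT^\flat1_I)(x)\gtrsim\sigma(I)/|x-x_I|$. This controls the part of the integral in $\cA_1$ outside $3I$, and $\cA$ controls the part over $3I$. Hence $\cA_1\lesssim\mathfrak N$.\qed

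\end{document}
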